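\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator*{\colim}{colim}

\title{Knotted surfaces in $4$-manifolds after trivial stabilisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Adding an unknotted tube to a surface in a $4$-manifold does not change its knot group. We determine what else is left after many such tubes have been added, with no restriction on the knot group or on the compact oriented $4$-manifold. For a surface with boundary, the space of all isotopic surfaces, marked by their knot groups, acquires the homology of an explicit space of sections. A single surface, closed or not, becomes determined by one homotopy class of maps. In particular, topologically isotopic surfaces always become smoothly isotopic.
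\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $X$ be a smooth, compact, connected, oriented $4$-manifold. Surfaces in $X$ are smooth, compact, oriented and properly embedded, and isotopies fix $\partial X$. A \emph{stabilisation} of a surface $F$ removes two discs and joins the resulting circles by a tube, respecting orientations. It is \emph{trivial} if it is the connected sum with an unknotted torus in a small ball. For $F$ connected we write $F^{(k)}$ for the result of $k$ trivial stabilisations.

Baykur and Sunukjian \cite{BS} proved that homologous surfaces have a common stabilisation, and Singh \cite{Singh} showed how to obtain the tubes from a regular homotopy. Their tubes may destroy the knot group $\pi_1(X\setminus F)$, whereas trivial tubes preserve it. We ask what else survives trivial stabilisation, both of the isotopy class of $F$ and of the topology of the space of all surfaces isotopic to $F$.

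Write $SF$ for the normal circle bundle of $F$, viewed as the boundary of a tubular neighbourhood.

\begin{definition}
A \emph{peripheral triple} $(G,P,m)$ consists of a finitely presented group $G$, a finitely generated subgroup $P$, and a central element $m$ of $P$. The Lie group $\widehat P=(P\times\R)/\langle(m,-1)\rangle$ maps onto the circle with kernel $P$. So $Q=B\widehat P$ carries a complex line bundle $N$ whose circle bundle is $BP$. The \emph{target} of the triple is the homotopy pushout
\[Y=BG\cup_{BP}D(N),\]
which contains $Q$ as the zero section of the disc bundle $D(N)$.
\end{definition}

By thickening finite subcomplexes, we regard $Y$ as an increasing union of smooth manifolds, each meeting $Q$ in a submanifold of codimension two with normal bundle $N$. Compact families of maps are understood to lie in one of these manifolds. We call a smooth map to $Y$ \emph{transverse} if it is transverse to $Q$.

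\begin{definition}
A transverse map $f\colon X\to Y$ is a \emph{marking} of the surface $F=f^{-1}(Q)$ if $F$ is connected, $\pi_1(X\setminus F)\to G$ is an isomorphism, and $\pi_1(SF)\to P$ is onto.
\end{definition}

Every connected surface has a marking, where $G$ is its knot group, $P$ is the image of $\pi_1(SF)$, and $m$ is a meridian; see Lemma~\ref{classify}. Every marking is \emph{$2$-connected}, that is, bijective on $\pi_1$ and surjective on $\pi_2$; see Lemma~\ref{tubing}.

Fix a transverse map $b\colon\partial X\to Y$ for which the link $J=b^{-1}(Q)$ is nonempty. Let $\M(b)$ be the space of markings which equal the product extension of $b$ near $\partial X$. Gluing on a collar that contains $J\times[0,1]$ with one trivial tube defines a map $\sigma\colon\M(b)\to\M(b)$.

Let $\F(b)$ be the space of \emph{formal markings}. These are pairs of a $2$-connected map $f\colon X\to Y$ and a bundle map $TX\to f^*TY$ which is transverse to $Q$ at each point of $f^{-1}(Q)$, with the same boundary condition. Up to weak equivalence, $\F(b)$ is a union of components of the space of sections, fixed on $\partial X$, of a bundle over $X$ whose fibre is the homotopy pushout
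\[Z=BG\cup_{BP\times_QV}V.\]
Here $V\to Q$ is the bundle of linear surjections $\R^4\to N$, with fibre homotopy equivalent to $S^2\times S^3$. Gluing on a collar is a homotopy equivalence of $\F(b)$. Our main result says that every knotted surface satisfies a stable $h$-principle in homology.

\begin{theorem}\label{main}
For every $X$, every peripheral triple and every $b$ as above, taking derivatives induces an isomorphism
\[H_*(\M(b);\Z)[\sigma^{-1}]\;\xrightarrow{\ \cong\ }\;H_*(\F(b);\Z).\]
\end{theorem}

To translate this into a statement about surfaces, let $\M(F)$ and $\F(F)$ be the components containing a marking of $F$. Then
\[\colim_k H_*(\M(F^{(k)}))\cong H_*(\F(F)).\]
The space $\M(F)$ is weakly equivalent to a covering space of the space of surfaces isotopic to $F$. If $\partial X$ is connected, it is the cover corresponding to the loops that act trivially on the knot group. For a closed surface the theorem applies after removing a small ball centred on the surface. For $2$-knots the answer is as follows.

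\begin{corollary}\label{twoknots}
Let $D\subset D^4$ be the disc obtained by puncturing a $2$-knot with group $G$, and let $BG^+$ be $BG$ with a $2$-cell attached along a meridian. Then
\[\colim_k H_*(\M(D^{(k)}))\cong H_*\big(\Omega^4_0(BG^+\vee S^4\vee S^5\vee S^7)\big).\]
\end{corollary}

The stable homology therefore depends on the knot. For a spun knot $BG^+$ is contractible, and the stable second Betti number is $0$. For a Cappell--Shaneson knot \cite{CS2}, $BG$ is a closed manifold with the homology of $S^1\times S^3$. Then $BG^+\simeq S^3\vee S^4$, and the two Whitehead products in degree $6$ make the stable second Betti number $2$.

For single surfaces we need no boundary, and the tangential data reduce to the genus.

\begin{theorem}\label{class}
Let $F_0,F_1\subset X$ be connected surfaces with the same genus and the same, possibly empty, boundary. Then $F_0^{(k)}$ and $F_1^{(k)}$ are isotopic for some $k$ if and only if $F_0$ and $F_1$ have markings, with a common target, which are homotopic rel $\partial X$.

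Moreover, a map $X\to Y$ whose restriction to $\partial X$ is transverse is homotopic rel $\partial X$ to a marking if and only if it is $2$-connected.
\end{theorem}

Theorem~\ref{main} is an analogue of the Madsen--Weiss theorem \cite{MW}. The closest earlier result is due to Cantero and Randal-Williams \cite{CRW}, who computed the stable homology of spaces of surfaces in simply connected manifolds of dimension at least five. In those dimensions there is no knot group. They also obtain a stable range. We do not, and no uniform range is possible, since the number of tubes needed to make two surfaces isotopic is unbounded \cite{Auckly,Guth}.

The outline of our proof, with parametrised surgery, invariance under gluing and then group completion, follows Galatius and Randal-Williams \cite{GRW1,GRW2} and \cite{CRW}. The main difficulty here is invariance under gluing. A tube can be trivial on each surface of a family without being trivial in the family, and capping off a boundary circle may have no inverse supported in a collar.

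Theorem~\ref{class} is modelled on Kreck's stable classification of manifolds \cite{Kreck}. For cyclic knot groups compare Hosokawa and Kawauchi \cite{HK} and \cite{BS}. The space $Y$ is a relative of the rack space of Fenn, Rourke and Sanderson \cite{FRS}, and Lemma~\ref{tubing} is an instance of ambient surgery in codimension two, as in \cite{CS1}.

\subsection{The topologically flat case}
The invariant in Theorem~\ref{class} does not see the smooth structure, so we obtain the following.

\begin{corollary}\label{top}
If two connected smooth surfaces in $X$ are topologically ambiently isotopic, then they are smoothly isotopic after finitely many trivial stabilisations.
\end{corollary}

For cyclic knot groups this is in \cite{BS}. We have found no statement in the literature covering all knot groups in all oriented $4$-manifolds. Galvin, Orson and Powell \cite{GOP} study the analogous question for connected sums of $X$ with $S^2\times S^2$. Galvin and Kasprowski \cite{GK} show that the corresponding statement for equivalence of surfaces, in place of isotopy, can fail.

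\subsection{Plan of the paper}
\begin{itemize}
\item \textbf{Section~\ref{sec:colour}:} We describe transverse maps as coloured surfaces, and prove Theorem~\ref{class} and Corollary~\ref{top}.
\item \textbf{Sections~\ref{sec:tube} and~\ref{sec:cap}:} We prove the \emph{tube lemma} and the \emph{cap lemma}. They imply that the stable homology does not change when a suitable cobordism is glued to the boundary.
\item \textbf{Section~\ref{sec:proof}:} We free part of the boundary, apply Gromov's $h$-principle, and deduce Theorem~\ref{main} from a surgery statement.
\item \textbf{Section~\ref{sec:surgery}:} We prove the surgery statement.
\end{itemize}

\section{Coloured surfaces and tubes}\label{sec:colour}
Fix a peripheral triple. Surfaces need not be connected unless we say so.

\subsection{Colourings}
\begin{definition}
Let $L$ be a cooriented proper submanifold of codimension two in a manifold $M$. A \emph{colouring} of $L$ is a principal $G$-bundle over $M\setminus L$, together with a reduction to $P$ over $SL$ which has monodromy $m$ around each fibre.
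\end{definition}

A transverse map to $Y$ induces a colouring of the preimage of $Q$.

\begin{lemma}\label{classify}
If $M$ is compact, every colouring is induced by a transverse map. If such a map is given near a closed subset of $M$, it can be kept there.
\end{lemma}
\begin{proof}
Lift the rotation of $SL$ to a flow on the $P$-bundle. Its time one map is $m$, so the total space becomes a principal $\widehat P$-bundle over $L$. Classify this by a map $L\to Q$. That map is covered by a map from the normal disc bundle to $D(N)$, which classifies the $P$-bundle on $SL$. Extend over the exterior by a classifying map for the $G$-bundle. Both steps can be done relative to a closed subset.
\end{proof}

Applying this to products of $X$ with parameter spaces shows that a family of transverse maps is determined, up to contractible choice, by its family of coloured surfaces. We pass freely between the two, and call a coloured surface \emph{marked} if it comes from a marking. A colouring fixed on a nonempty boundary has no automorphisms. This gives the description of $\M(F)$ as a covering space.

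Choose a basepoint off $F$ and trivialise the $G$-bundle there. This gives a monodromy homomorphism $\rho\colon\pi_1(X\setminus F)\to G$. A \emph{lasso} is a path in the exterior from the basepoint to $SF$. It determines a positive meridian, and transporting the reduction along it gives a \emph{colour} $gP\in G/P$. The meridian then has monodromy $gmg^{-1}$. We call $F$ \emph{full} if it is nonempty and $\rho$ is onto. In that case every component of $F$ has lassos of every colour.

\subsection{Tubes}
A \emph{tube} for $F$ is an embedding of a model $4$-ball meeting $F$ in two standard discs. To \emph{attach} it is to replace the discs by the standard annulus. Its \emph{core} is the standard arc between the discs, which we also view as a path in the exterior with ends on $SF$. A compact family of tubes can be shrunk into any neighbourhood of the cores, so we treat tubes with disjoint cores as disjoint.

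We recall two facts; see \cite{Boyle}. Tubes with homotopic cores are isotopic: homotopy implies isotopy for arcs in a $4$-manifold, and the framing can be corrected by rotating one foot. Attaching a tube replaces $\pi_1(X\setminus F)$ by the quotient in which the meridians at its two feet are identified.

A tube is \emph{admissible} if transport along its core matches the reductions at its two ends. Exactly in this case, the colouring extends over the stabilised surface. The extension is unique, and the trace of the stabilisation is coloured, so the homotopy class of the map to $Y$ is unchanged. The same holds on adding a small unknotted sphere of any colour.

\begin{lemma}\label{trivial}
On a marked surface, any two admissible cores are homotopic. Attaching an admissible tube is a trivial stabilisation, and the result is marked.
\end{lemma}
\begin{proof}
Close up an admissible core by a path in $SF$. The monodromy of the resulting loop lies in $P$. Since $\rho$ is injective and $\pi_1(SF)\to P$ is onto, the core is homotopic into $SF$, which is connected.
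\end{proof}

\begin{lemma}\label{tubing}
A marking is $2$-connected. Conversely, a full coloured surface whose map to $Y$ is $2$-connected becomes marked after attaching finitely many disjoint admissible tubes.
\end{lemma}
\begin{proof}
Let $f$ be a marking. By van Kampen's theorem, $\pi_1X$ and $\pi_1Y$ are both $G/\langle\langle m\rangle\rangle$. A sphere in $Y$ transverse to $Q$ consists of normal discs, joined to the basepoint by lassos, and a remaining disc in $Y\setminus Q$. A lasso in $Y$ is determined up to homotopy by its colour, so the lassos and normal discs lift to $X$. The boundary of the remaining disc lifts to a loop which is trivial in $\pi_1(X\setminus F)=G$. Any filling of this loop will do, since $\pi_2(Y\setminus Q)=0$. So $f$ is onto on $\pi_2$.

For the converse, let $\overline\pi$ be the quotient of $\pi_1(X\setminus F)$ in which the meridians of any two lassos of the same colour are identified. By fullness each colour $q$ has a meridian $x_q\in\overline\pi$, and $gx_qg^{-1}=x_{\rho(g)q}$. We claim that $\overline\pi\to G$ is injective.

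Let $\gamma$ be a loop in $\ker\rho$. Then $f(\gamma)$ bounds a disc $D'$ in $Y\setminus Q$, and so $\gamma$ bounds a disc $D$ in $X$, which we make transverse to $F$. As $f$ is onto on $\pi_2$, we may choose $D$ so that $f(D)\cup D'$ extends to a transverse map of a $3$-ball. The preimage of $Q$ is a coloured tangle, possibly with closed components, whose ends lie on $D$.

Send each meridian of this tangle of colour $q$ to $x_q$. The Wirtinger relations hold by the formula above, so we get a homomorphism from the group of the tangle to $\overline\pi$. On the punctured disc $D$ it agrees with the map induced by $D\to X$, since it does so on meridians. The loop $\gamma$ is trivial in the group of the tangle, as it bounds $D'$. This proves the claim.

Since $G$ is finitely presented, $\ker\rho$ is normally generated by finitely many elements. So finitely many of the identifications suffice, and each is made by an admissible tube. By fullness, further admissible tubes connect the surface. Finally, for each generator of $P$ attach a tube whose core represents it. This puts the generator in the image of $\pi_1(SF)$.
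\end{proof}

\begin{remark}\label{fill}
If $X\to Y$ is onto on $\pi_1$, then the image of $\rho$ surjects onto $G/\langle\langle m\rangle\rangle$. Together with finitely many conjugates of $m$ it therefore generates $G$. So the surface becomes full after adding finitely many small coloured spheres.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{class}]
The last statement follows from Remark~\ref{fill} and Lemma~\ref{tubing}. Isotopies and trivial stabilisations preserve the homotopy class of a marking, which gives one direction of the first statement.

For the other, let $F$ be full, with $2$-connected map to $Y$. Define $[F]$ to be the class, up to isotopy and trivial stabilisation, of a marked surface obtained from $F$ by attaching admissible tubes. This is well defined. Indeed two such systems of tubes can be made disjoint, and by Lemma~\ref{trivial} attaching both gives a trivial stabilisation of either result.

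By the same argument, $[F]$ is unchanged by attaching an admissible tube. It is also unchanged by adding a small coloured sphere: by fullness an admissible tube joins the sphere to $F$, and this gives back $F$.

Take a generic homotopy between markings of $F_0$ and $F_1$. The preimage of $Q$ is a coloured cobordism in $X\times[0,1]$ on which time is a Morse function. Across its critical points the surface changes by the birth or death of a small sphere, or by attaching or removing an admissible tube. Choose $x\in X$ such that $\{x\}\times[0,1]$ misses the cobordism. By Remark~\ref{fill}, we can add finitely many small spheres near $x$, constant in time, so that all the intermediate surfaces are full. Hence $[F_0]=[F_1]$. The two numbers of stabilisations agree because the genera do.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{top}]
Let $h$ be the end of the topological isotopy, with $h(F_0)=F_1$. By the uniqueness of normal bundles \cite[Section 9.3]{FQ}, we may assume that $h$ is a bundle map on tubular neighbourhoods. Let $f_1$ be a marking of $F_1$. Then $f_1h$ is a continuous map of the kind constructed in Lemma~\ref{classify}, so it is homotopic rel boundary to a marking of $F_0$. It is also homotopic rel boundary to $f_1$. Apply Theorem~\ref{class}.
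\end{proof}

\subsection{Making disjoint choices}
We will twice need to choose arcs locally in a parameter space and keep them disjoint. The following plays the role of \cite[Theorem 6.2]{GRW1}.

\begin{lemma}\label{cover}
Let $K$ be a compact polyhedron of dimension at most $k$. For $x\in K$ and $0\le j\le k$, suppose given a set of \emph{choices of type $j$}, each with a compact \emph{spine} in $X$. Assume:
\begin{enumerate}[(i)]
\item every choice at $x$ extends to a continuous family of choices near $x$;
\item given finitely many choices at $x$ of types less than $j$, there is one of type $j$ whose spine misses theirs.
\end{enumerate}
Then there are an open cover $W_0,\ldots,W_k$ of $K$ and a family of choices of type $j$ over each $\overline{W_j}$, with disjoint spines over the intersections. The spines can also be made to avoid finitely many given compact families, if this is possible in \textup{(ii)}.
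\end{lemma}
\begin{proof}
Put $K_0=K$. Suppose that $K_j$ has dimension at most $k-j$, and that finitely many families of lower type have been chosen, each over a compact set. By (i) and (ii), we can triangulate $K_j$ so finely that each $(k-j)$-simplex has a compact neighbourhood in $K$ carrying a family of type $j$ disjoint from all of these. Let $K_{j+1}$ be the $(k-j-1)$-skeleton, and continue.

Now choose $W_k,\ldots,W_0$ in that order. The sets $\delta\setminus(W_{j+1}\cup\dots\cup W_k)$, for $\delta$ a $(k-j)$-simplex of $K_j$, are compact and disjoint. Let $W_j$ be a union of small neighbourhoods of them with disjoint closures.
\end{proof}

\section{The Tube Lemma}\label{sec:tube}
From now on fix $b$, and a $3$-ball $B\subset\partial X$ missing $J$. We perform the stabilisation $\sigma$ away from $B$. For a coloured link $\ell$ in the interior of $B$, let $\M(\ell)$ be the space of marked surfaces with boundary $J\sqcup\ell$, and put
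\[H(\ell)=H_*(\M(\ell))[\sigma^{-1}].\]

\begin{definition}
A \emph{slab} from $\ell$ to $\ell'$ is a coloured surface $W\subset B\times[a,a']$ with boundary $\ell\times\{a\}\cup\ell'\times\{a'\}$, where the colouring is fixed on the wall $\partial B\times[a,a']$. It is \emph{good} if every component of $W$ meets the bottom $B\times\{a\}$, and $\pi_1(B\setminus\ell)\to\pi_1(B\times[a,a']\setminus W)$ is onto.
\end{definition}

Composites of good slabs are good. A slab on which height is a Morse function without minima is good, since its exterior is built from the bottom by attaching handles of index $2$ and $3$. Gluing a good slab to a marked surface gives a connected surface whose group is a quotient of the old one, so the result is again marked. A good slab therefore induces a map $H(\ell)\to H(\ell')$.

\begin{lemma}[Tube Lemma]\label{tubelemma}
The slab obtained by attaching one admissible tube to $\ell\times[0,1]$ induces an automorphism of $H(\ell)$.
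\end{lemma}
\begin{proof}
Let $\tau\colon\M(\ell)\to\M(\ell)$ glue on this slab. It commutes with $\sigma$ up to homotopy. So it suffices to show that every class in $H_*(\M(\ell))$ is killed by a power of $\Delta=\tau_*-\sigma_*$.

\emph{Reduction to one surface.} Put $X_n=X\cup\partial X\times[0,n]$, and extend surfaces over $X_n$ as products. Let $E_n$ be the space of surfaces $F\in\M(\ell)$ with an ordered list of $n$ disjoint admissible tubes in $X_n$. By isotopy extension, $E_n\to\M(\ell)$ is a Serre fibration. Call its fibre $E_n(F)$.

Let $\alpha_i$ and $\beta_i$ be the copies in $\partial X\times[i-1,i]$ of the tubes defining $\tau$ and $\sigma$. Appending $\alpha_{n+1}$ or $\beta_{n+1}$ gives two maps $E_n\to E_{n+1}$ over $\M(\ell)$, which become $\tau$ and $\sigma$ on attaching the tubes. We write $\Delta$ also for their difference on homology. It acts on the Serre spectral sequences.

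We will show that $\Delta^{k+1}z=0$ for each $z\in H_k(E_n(F))$. The colimit of the spectral sequences along $\Delta$ then vanishes, and so does $\colim_\Delta H_*(E_n)$. Since $E_0=\M(\ell)$, this proves the lemma. Below, $i$ ranges over $n<i\le n+k+1$.

\emph{Disjoint isotopies.} We first find isotopies from $\alpha_i$ to $\beta_i$, in $X_{n+k+1}$, whose cores sweep out pairwise disjoint sets $R_i$. By Lemma~\ref{trivial} there are homotopies of the cores. These are maps of squares, each with two sides on $F$ and two \emph{free} sides.

The sides on $F$ can be homotoped, rel endpoints, to disjoint embedded arcs. To see this, choose them one at a time. The complement of the earlier arcs and the other endpoints is connected and carries $\pi_1(F)$. Take any embedded arc in it with the right ends, and correct its homotopy class by pushing one end around a loop.

Now make the squares generic. Two different squares meet in finitely many interior points. Remove each such point by a finger move of one square along an arc in the other, out across a free side. A generic homotopy of an arc is an isotopy, and the framings can be corrected at one foot. This gives the sets $R_i$.

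\emph{General position.} Represent $z$ by a cycle in a family of configurations over a compact $k$-dimensional polyhedron $K$, smooth on each simplex. For a core to meet $R_i$ is a condition of codimension one, both for its interior in $X$ and for its feet in $F$. Perturb the $R_i$ one after another, fixing their free sides, which lie outside $X_n$. By transversality, the parameters whose cores meet each of the first $j$ of them form the image of a countable union of manifolds of dimension at most $k-j$. Hence the open sets
\[K_i=\{x\in K:\text{the cores at }x\text{ miss }R_i\}\]
cover $K$. Subdivide $K$ so that each simplex lies in some $K_i$.

\emph{The null-homology.} Let $e$ be the $1$-cell of $[0,1]$, and $c=\partial e$. Let $\mathcal C$ be the complex of cellular chains of $K\times[0,1]^{k+1}$ spanned by the products $\delta\times\prod_i\epsilon_i$, where $\delta$ is a simplex, $\epsilon_i\in\{c,e\}$, and $\epsilon_i=c$ unless $\delta\subset K_i$. Filter $\mathcal C$ by the dimension of $\delta$. The part belonging to each $\delta$ has the acyclic complex $\langle e,c\rangle$ as a tensor factor. So $\mathcal C$ is acyclic.

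The support of $\mathcal C$ maps to $E_{n+k+1}(F)$: at $(x,(s_i))$, append to the configuration at $x$ the tubes at stage $s_i$ of the isotopies. All the cores are disjoint by construction. The cycle $z\times c\times\dots\times c$ bounds in $\mathcal C$, and it maps to $\pm\Delta^{k+1}z$.
\end{proof}

\section{The Cap Lemma}\label{sec:cap}
We pass from tubes to all good slabs. A slab $W$ with a single saddle has a coloured mirror image $\overline W$. Both composites of $W$ and $\overline W$ are products with one admissible tube attached. By the tube lemma, \emph{a slab with a single saddle induces an isomorphism.}

This argument fails for a maximum, since the mirror image of a cap is not good. Indeed the colour of the capped circle need not occur on the rest of the boundary.

Fix a model surface $C\subset D^3\times\R$, and write $\theta$ for the last coordinate. It is the product of an unknot with $(-\infty,-1]$, closed off by a standard disc in $-1\le\theta<0$ with a single maximum.

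\begin{lemma}[Cap Lemma]\label{caplemma}
Let $O$ be a coloured unknot split from $\ell$. Capping off $O$ induces an isomorphism $H(\ell\sqcup O)\to H(\ell)$.
\end{lemma}
\begin{proof}
Choose disjoint balls $B_0,B_1,\ldots$ inside a ball missing $\ell$, and unknots $O_i\subset B_i$ of the same colour as $O=O_0$. An \emph{$i$-tether} for $F\in\M(\ell)$ is an embedding of $D^3\times[-2,0]$ in $X$ which meets $\partial X$ in a fixed parametrisation $D^3\times\{0\}\cong B_i$, and which pulls $F$ back to $C$, with the colour of $O_i$. For a finite set $S$ of indices, let $T_S$ be the space of surfaces in $\M(\ell)$ with disjoint $i$-tethers for $i\in S$.

If we ignore the surface, such tuples of embeddings form a contractible space. So by isotopy extension we may fix them and delete their images. This changes neither the knot group, nor the peripheral subgroup, nor connectedness. Thus
\[T_S\simeq\M\big(\ell\sqcup\textstyle\bigsqcup_{i\in S}O_i\big),\]
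and forgetting a tether corresponds to capping off its circle.

Suppose $i,j\in S$ are distinct. Splitting $O_j$ off $O_i$ by a saddle and then capping it is the identity. Since the saddle induces an isomorphism, so does the cap. Hence all the maps between the $T_S$ with $S\neq\emptyset$ are homology isomorphisms after inverting $\sigma$.

These spaces form a semi-simplicial space, indexed by the faces of the infinite simplex. We claim that its realisation maps to $\M(\ell)$ by a weak equivalence. Take a family over $D^k$ with a lift over $\partial D^k$. After discarding small barycentric coordinates, the lift uses finitely many compact families of tethers. Choose $k+1$ indices not used in it, one for each type in Lemma~\ref{cover}.

A marked surface has lassos of every colour, so it has $i$-tethers. Their cores are arcs, which we take as the spines, and which can be made to miss any given arcs belonging to other indices. Lemma~\ref{cover} gives families of tethers over an open cover of $D^k$, disjoint from each other and from the old ones after shrinking. A partition of unity defines a lift over $D^k$. Over $\partial D^k$ it is joined to the old lift by a linear homotopy of barycentric coordinates. This proves the claim.

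After inverting $\sigma$, the spectral sequence of the semi-simplicial space computes the homology of the infinite simplex with a locally constant coefficient system. So $T_{\{0\}}\to\M(\ell)$ becomes a homology isomorphism.
\end{proof}

\begin{proposition}\label{glue}
Every good slab induces an isomorphism $H(\ell)\to H(\ell')$.
\end{proposition}
\begin{proof}
A slab without minima is a composite of isotopies, saddles and caps, so it induces an isomorphism. Let $W$ be any good slab. Isotope it so that its minima come first, creating small split unknots $O_1,\ldots,O_r$ near the basepoint.

By goodness, a short lasso to $O_j$ is homotopic in the exterior of $W$ to a lasso in the bottom that ends on $\ell$. The two have the same colour. So there is an admissible tube from $\ell$ to $O_j$ whose core lies in a level and misses the discs bounded by these unknots. Such a tube consists of two saddles, the first of which cancels the minimum. Attaching these $r$ tubes gives a slab $W'$ isotopic to one without minima.

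On the other hand, by goodness any core on $W$ is homotopic into a collar of the bottom. So $W'$ is isotopic to the composite of $r$ slabs as in the tube lemma, followed by $W$. Hence $W$ induces an isomorphism.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}
Choose a collar $\partial X\times[0,1]\subset X$ with coordinate $t$, where $t=1$ on $\partial X$. Write $X_a$ for the complement of $\{t>a\}$, and extend $b$ over the collar as a product. Define two spaces.
\begin{itemize}
\item $\D$ consists of the $2$-connected transverse maps $X\to Y$ which equal $b$ near the closed set $(\partial X\setminus\mathring B)\times[0,1]$.
\item $\D_0$ consists of the transverse maps $B\times[0,1]\to Y$ which equal $b$ near the wall $\partial B\times[0,1]$.
\end{itemize}
Nothing is required on $B\times\{1\}$, nor in the second case on $B\times\{0\}$, so pieces of surface may enter and leave there.

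A \emph{level} $a\in(0,1)$ is \emph{regular} for $f$ if $f$ is transverse on $B\times\{a\}$. For a finite nonempty set $A$ of levels, let $V_A\subset\D_0$ be the open set on which the levels in $A$ are regular and the slabs between consecutive ones are good. Let $U_A\subset\D$ be the open set on which this holds and, in addition, the surface in $X_{\min A}$ is marked. Both conditions pass to nonempty subsets of $A$. We obtain semi-simplicial spaces $U_\bullet$ and $V_\bullet$, whose $p$-simplices are the disjoint unions over all $A$ with $p+1$ elements.

\begin{proposition}\label{surgery}
The forgetful maps $\|U_\bullet\|\to\D$ and $\|V_\bullet\|\to\D_0$ are weak equivalences.
\end{proposition}

We prove this in Section~\ref{sec:surgery}. We also use two standard results.

The first is Gromov's theorem \cite[Section 7.2]{EM}. An open, diffeomorphism invariant differential relation satisfies the parametric $h$-principle relative to a closed subset, provided each component of the complement has an exit to infinity. We apply it to the relation of being transverse to $Q$, after adding open collars along the free boundary. It shows that $\D$ and $\D_0$ are weakly equivalent to the corresponding spaces $\D^{\mathrm f}$ and $\D_0^{\mathrm f}$ of formal maps.

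The second is the homology fibration theorem of McDuff and Segal \cite{MS}; see also \cite[Section 6]{ERW}. Let $E_\bullet\to E'_\bullet$ be a map of semi-simplicial spaces for which every face map induces homology isomorphisms on homotopy fibres. Then each homotopy fibre of $E_0\to E'_0$ maps by a homology isomorphism to the corresponding homotopy fibre of $\|E_\bullet\|\to\|E'_\bullet\|$.

\begin{proof}[Proof of Theorem~\ref{main}]
Realise $\sigma$ by a modification in a half-ball of $X_0$ next to $J\times\{0\}$. It then acts on $\D$, on $\D^{\mathrm f}$ and on each $U_A$, and does not change the restriction to $B\times[0,1]$. We write $\operatorname{Tel}$ for its mapping telescope.

We first identify the homotopy fibres of the restriction $U_A\to V_A$. Put $a=\min A$, and define $V_A'$ like $V_A$ but with maps on $B\times[a,1]$. The restriction $V_A\to V_A'$ is a weak equivalence, because the lower end is free.

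The restriction $U_A\to V_A'$ is a Serre fibration. To lift a homotopy $g_s$, extend it over $B\times[a-\epsilon,1]$, starting at the given lift and keeping the levels in $[a-\epsilon,a]$ regular. On level $t$ of this interval use $g_{\chi(t)s}$, where $\chi$ is $0$ near $a-\epsilon$ and $1$ near $a$. The result is transverse, since each of these levels is. The fibre is weakly equivalent to $\M(\ell)$, where $\ell$ is the coloured link at level $a$.

Deleting a level other than the lowest does not change this fibre. Deleting the lowest level glues on a good slab. By Proposition~\ref{glue}, the homology fibration theorem applies to $\operatorname{Tel}U_\bullet\to V_\bullet$. Taking the fibre over $b$, where $\ell$ is empty, we find that
\[\operatorname{Tel}\M(b)\longrightarrow\operatorname{hofib}_b\big(\operatorname{Tel}\|U_\bullet\|\to\|V_\bullet\|\big)\]
is a homology isomorphism.

By Proposition~\ref{surgery} and Gromov's theorem, taking derivatives identifies the right-hand side with the homotopy fibre of $\operatorname{Tel}\D^{\mathrm f}\to\D_0^{\mathrm f}$. Restriction of formal maps is a fibration, and its fibre over $b$ is $\F(b)$. So this homotopy fibre is $\operatorname{Tel}\F(b)\simeq\F(b)$, and the composite map is given by taking derivatives.
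\end{proof}

\begin{proof}[Proof of Corollary~\ref{twoknots}]
Here $P=\langle m\rangle\cong\Z$, so $\widehat P\cong\R$ and we may take $Q$ to be a point. Then $V\simeq S^2\times S^3$, and $Z$ is the union of $BG$ and the join $S^1*V$ along the meridian. This circle is null-homotopic in the join, so
\[Z\simeq BG^+\vee\Sigma^2(S^2\times S^3)\simeq BG^+\vee S^4\vee S^5\vee S^7.\]
Since $X=D^4$, the space $\F(D)$ is equivalent to a component of $\Omega^4Z$.
\end{proof}

\section{Pillars and arches}\label{sec:surgery}
It remains to prove Proposition~\ref{surgery}. We need moves which improve a surface when they are complete, and which do no harm when they are only partly done.

\subsection{The moves}
Recall the model $C\subset D^3\times\R$. Let $C_2$ be two split copies of $C$. Let $C_2'$ be the result of attaching the standard tube to $C_2$, arranged to have one saddle and one maximum, both in $-1<\theta<0$, and no other critical points.

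A \emph{chimney} is an embedding $h\colon D^3\times[-2,1]\to X$ which avoids the region where the maps in $\D$ are fixed, takes $D^3\times\{1\}$ into $B\times\{1\}$, and for which $t\circ h$ is an increasing function of $\theta$ alone when $\theta\geq0$. Its \emph{base} is the image of $D^3\times[-2,0]$.
\begin{itemize}
\item A \emph{pillar} is a chimney with $h^{-1}(F)=C$. Its move translates $C$ upwards by $2$. This pushes a finger of $F$ out through the top.
\item An \emph{arch} is a chimney with $h^{-1}(F)=C_2$, where the two copies of $C$ have the same colour. Its move translates $C_2$ upwards by $2$, replaces it by the same translate of $C_2'$, and translates back. The replacement changes nothing in $\theta\le1$. The overall effect is to attach an admissible tube in the base.
\end{itemize}
Each move is a smooth path of coloured surfaces. At every stage the surface is unchanged in $\theta\le-1$, and has no minima in $\theta\geq-1$.

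In $\D_0$ we also allow \emph{free pillars}. Here the chimney runs vertically from $B\times\{0\}$ to $B\times\{1\}$ and misses $F$, and a copy of $C$ of any colour enters from below. We regard its base as lying below all levels.

\begin{lemma}\label{harmless}
Let $F'$ be any stage of one of these moves on $F$. Let $A$ be a finite set of levels which miss the base and are regular for both $F$ and $F'$. If $F$ lies in $U_A$, or in $V_A$, then so does $F'$.
\end{lemma}
\begin{proof}
Let $R$ be one of the regions on which a condition is imposed: either $X_{\min A}$ or the region between two consecutive levels. If $R$ lies below the base, nothing changes.

If $R$ lies above the base, the chimney crosses it in a ball $D^3\times[c,d]$ missing $F$, in which $F'$ is a good slab. Removing this ball changes neither the group of $R\setminus F$ nor that of its bottom. By van Kampen's theorem the new slab in $R$ is good.

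Suppose that $R$ contains the base. Let $R^-$ be obtained from $R$ by deleting the part $\theta>-1$ of the chimney. Then $F$ and $F'$ agree in $R^-$. We recover $F\cap R$ by adding one or two trivial discs. So $\pi_1(R^-\setminus F)\to\pi_1(R\setminus F)$ is an isomorphism, and the components and peripheral subgroups correspond. We recover $F'\cap R$ by adding a surface without minima. So $\pi_1(R^-\setminus F)\to\pi_1(R\setminus F')$ is onto, and no new components appear. Hence being good, or being marked, passes from $F$ to $F'$.
\end{proof}

\subsection{Proof of Proposition~\ref{surgery}}
We treat $\D$ first.

A \emph{level system} for a family $(f_x)_{x\in K}$ is an open set $\Lambda\subset K\times(0,1)$, projecting onto $K$, such that $f_x\in U_A$ for every finite nonempty $A\subset\Lambda_x$. A partition of unity turns a level system into a lift to $\|U_\bullet\|$, unique up to homotopy. Every lift arises in this way up to homotopy: discard small barycentric coordinates, and replace each level by a short interval.

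So let $K=D^k$, and take a smooth family over $K$ with a level system $\Lambda$ over $\partial K$. It suffices to deform the family to one with a level system, in such a way that the deformation has a level system over $\partial K\times[0,1]$ which starts inside $\Lambda$ and ends inside the new one.

\textbf{Step 1: Fullness.} We may assume that the family is radially constant in a collar of $\partial K$. There it is full. By Remark~\ref{fill} and compactness, a single finite list of coloured spheres makes every member full. Slide these spheres down from $B\times\{1\}$ next to the wall, and cut off this deformation in the collar of $\partial K$. Now every $f_x$ is full on $X_a$ for all $a$ near $1$.

\textbf{Step 2: Bands.} By Sard's theorem and compactness, there are finitely many closed sets $K_i$ whose interiors cover $K$, and disjoint compact intervals $I_i$, with the following properties. For $x\in K_i$, every level in $I_i$ is regular for $f_x$, and the surface below $I_i$ is full. Also $(K_i\cap\partial K)\times I_i\subset\Lambda$.

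Let $I(x)$ be the union of the $I_i$ with $x\in K_i$. Note that $I(x')\subset I(x)$ for $x'$ near $x$. The bands $t^{-1}(I(x))$ separate a bottom piece and some slabs.

\textbf{Step 3: Plans.} A \emph{plan} at $x$ is a finite set of disjoint pillars, followed by a finite set of disjoint arches for the resulting surface, all with bases missing the bands. We require that, once all its moves are complete, the surface lies in $U_A$ for every finite nonempty $A\subset I(x)$.

Plans exist. In each slab choose finitely many lassos, based on the wall, which reach every component and whose meridians generate the group of the complement. The bottom piece is full. So for each of these lassos there is a pillar of the same colour, based in the bottom piece and rising next to the wall. After raising the pillars, join each to the end of its lasso by an arch along that lasso. Every component of each slab now meets its bottom, and its group is generated by meridians of the pillars. So the slabs are good.

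The bottom piece is still full, and its map to $Y$ is still $2$-connected. By Lemma~\ref{tubing}, finitely many admissible tubes make it marked, and we realise these by arches. To turn a tube into an arch, move its core off the fixed region and through a point of $\mathring B\times(0,1)$ in the same piece, and run the chimney vertically upwards from there. A generic vertical segment misses the surface, since the projection of the surface to $B$ has measure zero.

The \emph{spine} of a plan is the graph formed by the cores and the axes of its chimneys, where a core that ends on a pillar is prolonged to the axis of that pillar. By general position, the spine can be chosen to miss any finite number of other spines. Taking thinner pillars and then thinner arches shrinks a plan into any neighbourhood of its spine. Finally, a plan at $x$ extends to nearby parameters, by isotopy extension and because $I(x')\subset I(x)$.

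By Lemma~\ref{cover} there are an open cover $W_0,\ldots,W_k$ of $K$ and a family of plans over each $\overline{W_j}$, which after shrinking are disjoint over the intersections.

\textbf{Step 4: The deformation.} Choose smooth functions $s_j\colon K\to[0,1]$, supported in $W_j$, with $\max_js_j=1$. Parametrise each plan by $[0,1]$. For $u\in[0,1]$, let $f_x^u$ be obtained from $f_x$ by running the $j$th plan until time $us_j(x)$, for all $j$ at once. This is a family of coloured surfaces, and hence of maps by Lemma~\ref{classify}.

Let $\Lambda'$ be the set of $(x,u,a)$ such that $a$ is regular for $f_x^u$, and $x\in\mathring K_i$ and $a\in\mathring I_i$ for some $i$. It is open, and it projects onto $K\times[0,1]$ by Sard's theorem. Near such a level, $f_x^u$ defines the original surface together with disjoint pieces in the chimneys. So the level remains regular if some of the moves are omitted, and we may apply Lemma~\ref{harmless} to the moves one at a time.

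If $x\in\partial K$, then $f_x$ lies in $U_A$ for every finite nonempty $A\subset I(x)$. By Lemma~\ref{harmless}, $f_x^u$ lies in $U_A$ whenever $A\subset\Lambda'_{x,u}$. If $u=1$, then at least one plan is complete. That plan alone puts the surface in $U_A$, and by Lemma~\ref{harmless} the other plans keep it there. Thus $\Lambda'$ is a level system over $\partial K\times[0,1]\cup K\times\{1\}$, and over $\partial K\times\{0\}$ it lies in $\Lambda$. This proves the proposition for $\D$.

For $\D_0$ there is no condition on a bottom piece. Omit Step 1 and the fullness requirement in Step 2, and use free pillars in Step 3, which are available in every colour. The rest of the argument is unchanged. This completes the proof of Proposition~\ref{surgery}, and with it that of Theorem~\ref{main}. \qed

\end{document}
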